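\documentclass[12pt]{article}
\title{Smooth functions in $P$-minimal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qan}{\mathbb{Q}_p^{\mathrm{an}}}
\newcommand{\QC}{\mathbb{Q}_{p,\mathcal{C}}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\LC}{\mathcal{L}_{\mathcal{C}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
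\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\begin{abstract}
We construct $P$-minimal expansions of $\Qp$ that are not reducts of the subanalytic structure $\Qan$. In fact, for a generic smooth function $f : \Zp \to \Qp$, the structure $(\Qan,f)$ is $P$-minimal and has definable Skolem functions, although $f$ is nowhere analytic. It follows that $\Qan$ is not maximal, that there is no largest $P$-minimal expansion of $\Qp$, and that two $P$-minimal structures can jointly interpret arithmetic. We also determine which expansions of $\Qp$ by smooth functions are $P$-minimal: they are the ones that define no superlinear function on the value group. These structures have definable Skolem functions, and they are model complete once derivatives and constants are named. Everything rests on a quantifier elimination theorem for $p$-adic quasianalytic classes, proved without Weierstrass division.
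\end{abstract}

\section{Introduction}

An expansion of the field $\Qp$ is \emph{$P$-minimal} if, in every elementarily equivalent structure, each definable subset of the field is semialgebraic. Haskell and Macpherson \cite{HM} introduced this notion as the $p$-adic counterpart of o-minimality. In this paper we construct new $P$-minimal structures, and we characterize the $P$-minimal structures that are generated by smooth functions.

\subsection{New $P$-minimal structures}
The basic examples are the pure field $\Qp$ \cite{macintyre} and its expansion $\Qan$ by all restricted analytic functions \cite{DD,DHM}. As far as we know, every $P$-minimal expansion of $\Qp$ in the literature is a reduct of $\Qan$, including the structure without Skolem functions found in \cite{CN}. Meanwhile a general theory has been developed, covering dimension \cite{HM}, the value group \cite{cluckers}, and differentiability and groups \cite{johnson}. And\'ujar Guerrero and Johnson \cite[Section~9]{AJ} ask whether their results on definable types and definable compactness extend to $P$-minimal fields. Behind questions of this kind lies a more basic one, which is the subject of this paper: does $P$-minimality over $\Qp$ reach beyond the subanalytic sets at all?

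We use ``smooth'' in the sense customary in ultrametric analysis, meaning that all iterated difference quotients extend continuously (see Section~\ref{smooth}). The smooth functions $\Zp \to \Qp$ form a Fr\'echet space $C^\infty(\Zp)$.

\begin{theorem}[{= Theorem~\ref{main}}] \label{main0}
For every $f$ in a comeagre subset of $C^\infty(\Zp)$, the structure $(\Qan,f)$ is $P$-minimal and has definable Skolem functions, and the Taylor series of $f$ diverges at every point.
\end{theorem}

Subanalytic functions are analytic on a dense open set \cite{DD}, so these are proper expansions of $\Qan$. The comeagre set is given by an explicit growth condition on Taylor coefficients (Definition~\ref{rapid}). The resulting structures cannot be amalgamated:

\begin{corollary}[{= Corollary~\ref{amalg}}]
Every smooth function on $\Zp$ is a difference $f - g$, and every closed subset of $\Zp$ is a set $\{x : f(x) = g(x)\}$, where $(\Qan,f)$ and $(\Qan,g)$ are both $P$-minimal. In particular, $\Qp$ has no largest $P$-minimal expansion.
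\end{corollary}

\subsection{Expansions by smooth functions}
Let $\Rr = (\Qp,+,\cdot,\Ff)$, where $\Ff$ is any family of smooth functions $\Zp^n \to \Qp$, for varying $n$, extended by zero. We name all elements of $\Qp$ by constants.

\begin{theorem}[{= Theorem~\ref{criterion}}] \label{criterion0}
The following are equivalent:
\begin{enumerate}
\item $\Rr$ is $P$-minimal.
\item Every definable function $\Nn \to \Nn$ on the value group is $O(n)$.
\item Every definable smooth germ with zero Taylor series is zero.
\end{enumerate}
\end{theorem}

Conditions (2) and (3) concern only the standard model, while (1) concerns all models. Two further properties come with them.

\begin{theorem}[{= Theorem~\ref{skolem}}] \label{skolem0}
If $\Rr$ is $P$-minimal, then it has definable Skolem functions. If moreover $\Ff$ is closed under partial derivatives, then $\Rr$ is model complete.
\end{theorem}

This applies to every family of restricted analytic functions, and gives a $p$-adic version of a theorem of Gabrielov \cite{gabrielov}. For example, $\Qp$ with the restricted exponential and constants is model complete. The model completeness theorem of Mariaule \cite{mariaule} for analytic families requires further functions to be added to the language.

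\subsection{Quasianalytic systems}
A \emph{quasianalytic system} is a class of smooth germs that is closed under composition, implicit functions, difference quotients and translation, and in which a germ is determined by its Taylor series (Definition~\ref{system}). The results above are deduced from the following.

\begin{theorem}[{= Theorem~\ref{qe}}] \label{qe0}
Let $\Cc$ be a quasianalytic system. The expansion of $\Qp$ by the functions of $\Cc$ and all semialgebraic functions has quantifier elimination, is $P$-minimal, and has definable Skolem functions.
\end{theorem}

The closest earlier work is over the reals. Rolin, Speissegger and Wilkie \cite{RSW} proved that real quasianalytic classes generate o-minimal structures, and deduced that there is no largest o-minimal expansion of the real field. Quantifier elimination for such classes is due to Rambaud \cite{rambaud} and Rolin and Servi \cite{RS}. Grigoriev \cite{grigoriev} and Le Gal \cite{legal} proved that generic smooth functions generate o-minimal structures.

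There are two obstacles in the $p$-adic setting. First, the proof in \cite{RSW} counts connected components, and the proofs for $\Qan$ in \cite{DD,DHM} use Weierstrass division. Neither tool is available here. We use an embedding test in the style of \cite{DMM}. Its difficult case is a function on an annulus, where the Laurent coefficients are only formal series and need not belong to $\Cc$. We handle this by making the monomialization algorithm of \cite{BM,RSW} respect a grading.

Second, the Denjoy--Carleman theorem supplies real quasianalytic classes, and we have nothing comparable. From Le Gal \cite{legal} we take the idea that a formal identity satisfied by a generic function should survive when the function is replaced by a polynomial. His argument uses algebraic independence of Taylor coefficients, which does not apply once all analytic functions are present. We use the growth of the coefficients instead. A related notion of transcendence over analytic functions appears in \cite{RSS}.

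\subsection{Outline}
Section~\ref{tools} collects facts on smooth germs and infinitesimals. Section~\ref{mono} proves the graded monomialization theorem. In Section~\ref{qesec} we deduce Theorems~\ref{criterion0}--\ref{qe0}. Section~\ref{generic} shows that a generic function generates a quasianalytic system, and proves Theorem~\ref{main0}. Apart from that last step, it can be read directly after Section~\ref{tools}.

\subsection{Notation}
``Definable'' and ``semialgebraic'' allow parameters. We write $\val$ and $|\cdot|$ for the $p$-adic valuation and absolute value. A \emph{polydisc} is a product of balls. Germs are taken at the origin, and $\hat{g}$ is the Taylor series of a germ $g$. We call $g$ \emph{flat} if $\hat{g} = 0$. The \emph{order} of a power series is the least degree of its terms.

We use the following standard facts on $p$-adically closed fields \cite{macintyre,PR,vdD}. The theory of $\Qp$ is model complete in the language of rings and has definable Skolem functions. A relatively algebraically closed subfield of a model is an elementary subfield. The $N$th powers have finite index in $\Qp^\times$.

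\section{Tools} \label{tools}

\subsection{Smooth functions} \label{smooth}
For a function $g$ on a polydisc in $\Qp^n$, put
\[
\nabla_i g(x,x_i') = \frac{g(x) - g(x_1,\ldots,x_i',\ldots,x_n)}{x_i - x_i'}.
\]
Say that $g$ is $C^0$ if it is continuous, and $C^{k+1}$ if it is continuous and each $\nabla_i g$ extends to a $C^k$ function of $n+1$ variables. We keep the name $\nabla_i g$ for the extension. Its restriction to $x_i = x_i'$ is the derivative $\partial_i g$. A function is \emph{smooth} if it is $C^k$ for all $k$, and a \emph{smooth germ} is the germ of a smooth function.

\begin{fact}[{\cite{schikhof,BGN,glockner1,glockner2}}] \label{calc}
\begin{enumerate}
\item Smooth germs form a ring, include the analytic germs, and are closed under composition.
\item If $g(T,Z)$ is a smooth germ with $g(0) = 0$ and $\partial g/\partial Z(0) \ne 0$, then the solution $Z = h(T)$ of $g = 0$ with $h(0) = 0$ is a smooth germ. The same holds for square systems with invertible Jacobian.
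\item The map $g \mapsto \hat{g}$ is a ring homomorphism commuting with composition and with each $\nabla_i$. If $g$ is flat, then $|g(x)| = O(|x|^k)$ for all $k$.
\end{enumerate}
\end{fact}

\subsection{Quasianalytic systems}
Let $\Cc = (\Cc_n)_{n \ge 0}$, where $\Cc_n$ is a $\Qp$-algebra of smooth germs in $n$ variables containing the coordinates. A \emph{$\Cc$-function} is a function $g$ on a polydisc such that the germ of $g(a + T)$ is in $\Cc$ for every point $a$ of the polydisc.

\begin{definition} \label{system}
We call $\Cc$ a \emph{system} if the following hold.
\begin{itemize}
\item[(S1)] If $g \in \Cc_m$ and $\Phi \in \Cc_n^m$ with $\Phi(0) = 0$, then $g \circ \Phi \in \Cc_n$.
\item[(S2)] In Fact~\ref{calc}(2), if $g \in \Cc_{n+1}$ then $h \in \Cc_n$.
\item[(S3)] If $g \in \Cc_n$, then $\nabla_i g \in \Cc_{n+1}$.
\item[(S4)] Every element of $\Cc_n$ is the germ of a $\Cc$-function.
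\end{itemize}
A system is \emph{quasianalytic} if it contains no non-zero flat germ.
\end{definition}

By (S2), a germ $U \in \Cc_n$ with $U(0) \ne 0$ is a unit, and if $U(0) = 1$ then $U$ has an $N$th root in $\Cc_n$ for every $N$.

\begin{remark} \label{generated}
Let $\Ff$ be a family of smooth functions on polydiscs. The smallest $\Cc$ satisfying (S1)--(S3) for which the members of $\Ff$ are $\Cc$-functions is a system, the system \emph{generated} by $\Ff$. Indeed, the germs satisfying (S4) include the generators and are preserved by the operations. For (S3), note that near a point off the diagonal, $\nabla_i g$ is a difference of two translates of $g$ divided by a unit.
\end{remark}

\textbf{Until the end of Section~\ref{qesub}, fix a quasianalytic system $\Cc$.} We identify its germs with their Taylor series, so that formal identities between them are true identities.

\begin{lemma} \label{division}
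Let $g \in \Cc_n$, and write $T' = (T_1,\ldots,T_{n-1})$.
\begin{enumerate}
\item For each $k$ we have $g = \sum_{i < k} a_i(T')T_n^i + T_n^k U$ with $a_i \in \Cc_{n-1}$ and $U \in \Cc_n$.
\item For each monomial $T^\beta$ we have $g = g_0 + T^\beta g_1$ with $g_0,g_1 \in \Cc_n$, where no monomial of $g_0$ is divisible by $T^\beta$. In particular, if $T^\beta$ divides $g$ formally, then it divides $g$ in $\Cc_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (S1) and (S3), $\Cc_n$ is closed under $g \mapsto (g - g|_{T_i = 0})/T_i$. For (1), apply this $k$ times with $i = n$. For (2), obtain $g_1$ by applying it $\beta_i$ times for each $i$.
\end{proof}

A germ is \emph{normal} if it is a monomial times a unit. By unique factorization of formal series and Lemma~\ref{division}(2), the factors of a normal germ are normal. We say that $g$ is \emph{regular of order $k$} if $g(0,T_n)$ has order $k$.

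\subsection{Infinitesimals}
Let $\LC$ be the language of rings with a constant for each element of $\Qp$, a symbol for each semialgebraic function $\Qp^n \to \Qp$, and a symbol for each $\Cc$-function, extended by zero. Let $\QC$ be the resulting structure on $\Qp$, and let $K$ be a monster model of its theory.

Let $R$ be the ring of $x \in K$ with $\val(x) \ge -n$ for some $n \in \Nn$. Its maximal ideal $\mu$ consists of the infinitesimals. Since $\Zp$ is compact, $R = \Qp \oplus \mu$, and we write $\st : R \to \Qp$ for the projection. We write $v$ for the valuation on $K$ with valuation ring $R$. Every element of $K^\times$ has the form $cx^N$ with $c \in \Qp^\times$, for any given $N \ge 1$.

A germ $g \in \Cc_n$ has a well-defined value $g(t) \in g(0) + \mu$ at each $t \in \mu^n$, and identities of germs hold on $\mu^n$. A substructure $M \subseteq K$ is an elementary subfield, because it is closed under semialgebraic functions. In particular, $M$ is relatively algebraically closed and $v(M^\times)$ is divisible.

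\begin{lemma} \label{closed}
Let $L$ be a field with $\Qp \subseteq L \subseteq K$. Suppose that $g(t) \in L$ for all $g \in \Cc_n$ and $t \in (L \cap \mu)^n$, and that $L$ contains every $x \in K$ having a positive power in $L$. Then $L$ is a substructure. A field embedding $L \to K$ over $\Qp$ that commutes with the germs of $\Cc$ is an $\LC$-embedding.
\end{lemma}
\begin{proof}
By (S2), the valued field $(L,v)$ is henselian. Its residue field is $\Qp$, the same as that of $K$, and its value group is divisible. A finite extension of $L$ inside $K$ is therefore immediate, and so trivial, as the residue characteristic is $0$. Thus $L$ is an elementary subfield, and by model completeness any field embedding $L \to K$ is elementary for the ring language. This deals with the semialgebraic functions. The value of a $\Cc$-function at a point $x$ of its polydisc is the value of a germ of $\Cc$ at $x - \st(x)$.
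\end{proof}

\section{Monomialization with weights} \label{mono}

Fix a small substructure $M \subseteq K$. We work with a group $H \subseteq K^\times$ and a \emph{weight} map $\wt : H \to \Qq$, chosen in one of two ways.
\begin{itemize}
\item Let $H = M^\times$ and $\wt = 0$.
\item Given $y \in K^\times$ with $v(y) \notin v(M^\times)$, let $H$ be the set of $t \in K^\times$ such that $t^N \in M^\times y^k$ for some $N \ge 1$ and $k \in \Zz$, and let $\wt(t) = k/N$.
\end{itemize}
In either case $H$ is closed under taking roots in $K$, and $\wt$ is a homomorphism with kernel $M^\times$. Since $v(t) \in \wt(t)v(y) + v(M^\times)$ in the second case, we always have
\begin{equation} \label{valwt}
v(t) = v(t') \implies \wt(t) = \wt(t') \qquad (t,t' \in H).
\end{equation}
Fix also a relatively algebraically closed subfield $A \supseteq H$ of $K$, and a field embedding $\sigma : A \to K$ whose restriction to $M$ is an $\LC$-embedding. Then $\sigma$ is elementary for the ring language, so it respects $R$, $\mu$ and $\st$.

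\subsection{Homogeneous germs}
A \emph{point} is a tuple $t \in (H \cap \mu)^n$. Given a point, we assign the weight $\wt(t_i)$ to the variable $T_i$. A germ is \emph{homogeneous of weight $k$} if all of its monomials have weight $k$.

\begin{lemma} \label{homog}
Let $t$ be a point and let $h \in \Cc_n$ be homogeneous of weight $k$. Then $h(t)$ is zero or is an element of $H$ of weight $k$, and $\sigma(h(t)) = h(\sigma t)$.
\end{lemma}
\begin{proof}
Assume $h \ne 0$. If all the weights are zero, then $t \in M^n$ and the lemma is clear. Otherwise, take $z \in H$ whose weight generates the group generated by the $\wt(t_i)$, and rescale so that $\wt(z) = 1$. Then $k \in \Zz$, and $t_i = m_i z^{k_i}$ with $m_i \in M^\times$ and $k_i \in \Zz$. For $x \in K^\times$, put $t(x) = (m_i x^{k_i})_i$.

We claim that $h(t(x))/x^k$ takes the same value at all $x$ with $t(x) \in \mu^n$. Let $x,x'$ be two such elements. By symmetry, assume $q = x'/x \in R$. Write $j^+ = \max(j,0)$ and $j^- = \max(-j,0)$. Let $s_i = t_i(x)$ if $k_i \ge 0$, and $s_i = t_i(x')$ otherwise. Then $t(x') = (q^{k_i^+}s_i)_i$ and $t(x) = (q^{k_i^-}s_i)_i$. Homogeneity gives the formal identity
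\[
Q^{k^-} h\bigl((Q^{k_i^+}S_i)_i\bigr) = Q^{k^+} h\bigl((Q^{k_i^-}S_i)_i\bigr).
\]
After substituting $Q = \st(q) + Q'$, both sides are germs of $\Cc$ in $(Q',S)$. Evaluating at $(q - \st(q),s)$ proves the claim. The same proof works with $\sigma(m_i)$ in place of $m_i$.

Suppose that $v(M^\times) \ne 0$. The inequalities $v(m_i) + k_i\gamma > 0$ have the solution $\gamma = v(z)$, so they have a solution in the non-trivial divisible group $v(M^\times)$. Thus $t(z_0) \in \mu^n$ for some $z_0 \in M^\times$. Put $m = h(t(z_0))/z_0^k \in M$. The claim gives $h(t) = mz^k$ and $h(\sigma t) = \sigma(m)\sigma(z)^k$, as required.

If $v(M^\times) = 0$, then $M = \Qp$ and the $k_i$ are non-zero of the same sign. So $h$ is a weighted homogeneous polynomial over $\Qp$, and the lemma is again clear.
\end{proof}

\subsection{Transforms}
An \emph{elementary transform} of a point $t$ replaces one coordinate $t_j$ by a new coordinate $t_j'$ in one of the following ways.
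\begin{itemize}
\item \emph{Ramification:} $t_j = c\,(t_j')^N$, where $c \in \Qp^\times$.
\item \emph{Blow-up:} $t_j = t^\beta(c + t_j')$, where $t^\beta$ is a non-constant monomial in the other coordinates, $v(t_j) \ge v(t^\beta)$, and $c = \st(t_j/t^\beta)$.
\item \emph{Translation:} $t_j = t_j' + h(t)$, where $h$ is a germ of $\Cc$ in the other variables, homogeneous of weight $\wt(t_j)$, with $h(0) = 0$.
\end{itemize}
In each case $t_j' \in (H \cap \mu) \cup \{0\}$. For a blow-up with $c \ne 0$ this follows from (\ref{valwt}), which gives $t_j/t^\beta \in M$. For a translation it follows from Lemma~\ref{homog}, and $t_j'$ is zero or has the same weight as $t_j$. If $t_j' = 0$, we delete this coordinate and set the corresponding variable to zero. A \emph{transform} is a composition of elementary transforms.

A transform produces a point $t'$ and a tuple $\Phi$ of germs of $\Cc$ with $\Phi(0) = 0$ and $t = \Phi(t')$. Each $\Phi_i$ is homogeneous of weight $\wt(t_i)$. This has two consequences. By Lemma~\ref{homog},
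\begin{equation} \label{sigmaphi}
\sigma t = \Phi(\sigma t').
\end{equation}
Also, pullback along $\Phi$ commutes with the Euler operator
\[
\theta = \sum_i \wt(t_i)\, T_i \partial_i,
\]
which multiplies each monomial by its weight.

If no coordinate is deleted, then pullback is injective. Indeed, each elementary step has non-zero Jacobian determinant. By the chain rule, the kernel of its pullback on formal series is closed under partial derivatives, and so it is zero.

When we say that something holds ``after a transform,'' we replace $t$ by $t'$ and each germ by its pullback.

\begin{lemma} \label{small}
\begin{enumerate}
\item If each of $F$, $G$ and $F - G$ is normal or zero, then one of $F$ and $G$ divides the other.
\item Let $T^\beta$ be a monomial in $T_1,\ldots,T_{n-1}$ with $v(t_n) < v(t^\beta)$. There is a transform that either deletes a coordinate, or keeps all normal germs normal and makes $T_n$ divide $T^\beta$.
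\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is \cite[Lemma~4.7]{BM}. If $F$ and $G$ are normal with incomparable exponents, then both exponents are minimal in the support of $F - G$, which is then neither zero nor normal.

(2) Induct on $|\beta|$. Choose $i$ with $\beta_i > 0$. If $v(t_i) \ge v(t_n)$, the blow-up $t_i = t_n(c + t_i')$ does the job. Otherwise, blow up by $t_n = t_i t_n'$ and apply the inductive hypothesis to $T^\beta/T_i$. Blow-ups that delete no coordinate keep monomials normal.
\end{proof}

\subsection{The algorithm}
\begin{theorem} \label{monom}
Let $t$ be a point and let $G_1,\ldots,G_r \in \Cc_n$. After a transform, each $G_j$ is normal or zero.
\end{theorem}

The proof follows \cite[Section~4]{BM} and \cite[Section~2]{RSW}, except in Step~2. The usual Tschirnhausen translation need not be homogeneous, so we translate by only part of it.

\begin{proof}
Induct on $n$, the case $n = 0$ being trivial. If some transform below deletes a coordinate, we finish by the inductive hypothesis. So assume this never happens. Non-zero germs then stay non-zero. By taking a product, it suffices to make a single non-zero germ $G$ normal.

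Write $T' = (T_1,\ldots,T_{n-1})$ and $t' = (t_1,\ldots,t_{n-1})$. A \emph{base transform} is a transform of $t'$ that leaves $t_n$ alone. By induction and Lemma~\ref{small}(1), a base transform makes any finitely many germs of $\Cc_{n-1}$ normal or zero, and linearly ordered by divisibility.

\emph{Step 1: making $G$ regular.} Write $G = \sum_i a_i(T')T_n^i$ formally, with $a_i \in \Cc_{n-1}$. Finitely many of the $a_i$ generate the ideal of $\Qp[[T']]$ generated by all of them. After a base transform, this ideal is generated by a monomial $D$. By Lemma~\ref{division}(2),
\[
G = D(T')\,F(T',T_n),
\]
where $F \in \Cc_n$ is regular of some order $k$. We now prove by induction on $k$ that every product of this form, with $D \in \Cc_{n-1}$ non-zero, can be made normal. Base transforms preserve $k$. If $k = 0$, we only need to make $D$ normal. Suppose $k \ge 1$.

\emph{Step 2: a homogeneous translation.} By (S2) and Lemma~\ref{division}(1),
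\[
\partial_n^{k-1}F = (T_n - h(T')) \cdot \text{unit}
\]
for some $h \in \Cc_{n-1}$ with $h(0) = 0$. Let $\kappa = \wt(t_n)$. As transforms commute with $\theta$, we may assume after a base transform that $(\theta - \kappa)h$ is zero or normal. The monomials of $(\theta - \kappa)h$ are exactly the monomials of $h$ of weight different from $\kappa$.

If $(\theta - \kappa)h = 0$, put $h_0 = h$. Otherwise $(\theta - \kappa)h = (T')^\beta \cdot \text{unit}$. Then $(T')^\beta$ has weight different from $\kappa$, occurs in $h$, and divides every monomial of $h$ of weight different from $\kappa$. So Lemma~\ref{division}(2) gives
\[
h = h_0 + (T')^\beta \cdot \text{unit},
\]
where $h_0 \in \Cc_{n-1}$ is homogeneous of weight $\kappa$. In both cases, translate $t_n$ by $h_0$. The new $t_n$ still has weight $\kappa$. Now write
\[
F = \sum_{i < k} b_i(T')T_n^i + T_n^k U,
\]
where $U$ is a unit and $b_i(0) = 0$. The coefficient $b_{k-1}$ is a unit times $h - h_0$. By (\ref{valwt}),
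\begin{equation} \label{notie}
v(b_{k-1}(t')) \ne v(t_n).
\end{equation}

\emph{Step 3: lowering the order.} Apply a base transform that makes $D$ and the non-zero $b_i$ normal, and orders the germs $b_i^{k!/(k-i)}$ by divisibility. If all the $b_i$ are zero, then $G$ is normal. Otherwise, ramify every base coordinate to order $k!$. There is then a non-constant monomial $\rho$ in $T'$ such that $b_i = \rho^{k-i}b_i'$, where $b_i' \in \Cc_{n-1}$ and at least one $b_i'$ is a unit.

Suppose $v(t_n) < v(\rho(t'))$. After the transform of Lemma~\ref{small}(2), the quotient $\rho/T_n$ is a germ. Its value at the point is infinitesimal, so it vanishes at the origin. Hence
\[
G = D\,T_n^k\Bigl(U + \sum_{i<k} b_i'\,(\rho/T_n)^{k-i}\Bigr)
\]
is normal.

Suppose instead that $v(t_n) \ge v(\rho(t'))$. Blow up by $t_n = \rho(t')(c + t_n')$. Then $F = \rho^k F_1$, where $F_1(0,T_n) = Q(c + T_n)$ and
\[
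Q(X) = U(0)X^k + \sum_{i<k} b_i'(0)X^i.
\]
So $F_1$ is regular of order less than $k$, unless $Q = U(0)(X - c)^k$. In that case $c \ne 0$, because some $b_i'(0)$ is non-zero, and then $b_{k-1}'(0) \ne 0$. This gives $v(b_{k-1}(t')) = v(\rho(t')) = v(t_n)$, contrary to (\ref{notie}). Thus the order drops, and we apply the inductive hypothesis to $(D\rho^k)F_1$.
\end{proof}

\section{Quantifier elimination and $P$-minimality} \label{qesec}

\subsection{Extending embeddings} \label{qesub}
\begin{proposition} \label{extend}
Let $M \subseteq K$ be a small substructure, let $\sigma : M \to K$ be an $\LC$-embedding, and let $y \in K \setminus M$. Let $y' \in K$ realize the image under $\sigma$ of the type of $y$ over $M$ in the ring language. Then $\sigma$ extends to an $\LC$-embedding of a small substructure containing $y$, with $y \mapsto y'$.
\end{proposition}
\begin{proof}
Let $A$ be the relative algebraic closure of $M(y)$ in $K$. Extend $\sigma$ to a field embedding $A \to K$ sending $y$ to $y'$. We distinguish two cases, and define \emph{admissible} tuples in each.

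\emph{Case I:} $v(y - a) \in v(M^\times)$ for all $a \in M$. Let $H = M^\times$. An admissible tuple is a tuple $(w,z)$, where $w$ is a tuple from $M \cap \mu$, and $z \in \mu$ has the form $(y - a)/b$ with $a,b \in M$. Such $z$ exist: take $b \in M$ with $v(b) = v(y)$ and subtract from $y/b$ its standard part.

\emph{Case II:} $v(y - a) \notin v(M^\times)$ for some $a \in M$. Replacing $y$ by $y - a$, assume $a = 0$. Let $H$ be the group attached to $y$ in Section~\ref{mono}. An admissible tuple is a point.

In both cases, any two admissible tuples are images of a single one under polynomial maps over $\Qp$ fixing the origin. In Case~II we concatenate them. In Case~I, if $z_i = (y - a_i)/b_i$ and $v(b_1) \le v(b_2)$, then
\[
z_1 = (b_2/b_1)z_2 + (a_2 - a_1)/b_1,
\]
where $b_2/b_1 \in M \cap R$ and the last term is in $M \cap \mu$.

\begin{claim} \label{prep}
Let $t$ be admissible and let $G$ be a germ of $\Cc$. Either $G(t) = G(\sigma t) = 0$, or there are $\lambda \in H$, an admissible $t'$ and a unit $U$ of $\Cc$ such that
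\[
G(t) = \lambda U(t'), \qquad G(\sigma t) = \sigma(\lambda)U(\sigma t').
\]
\end{claim}
\begin{proof}[Proof of the claim]
In Case~II this is Theorem~\ref{monom} together with (\ref{sigmaphi}).

In Case~I, write $t = (w,z)$ and $G = G(W,Z)$, and delete the zero coordinates of $w$. Apply Theorem~\ref{monom} to the point $w$, as in Step~1 of its proof. Then $G$ becomes either zero, or a monomial in $W$ times a germ that is regular in $Z$. So we may assume that $G$ is regular of order $k$, and we induct on $k$. If $k = 0$, then $G$ is a unit.

Let $k \ge 1$, and let $Z = h(W)$ solve $\partial_Z^{k-1}G = 0$. Since $h(w) \in M \cap \mu$, the tuple $(w,z - h(w))$ is admissible. After this change of variable,
\[
G = \sum_{i \le k-2} b_i(W)Z^i + Z^k U,
\]
with $U$ a unit. By the hypothesis of Case~I, we can write $z = \rho(1 + z')$ with $\rho \in M \cap \mu$ and $(w,z')$ admissible. Among $\rho^k$ and the $b_i(w)\rho^i$, let $\lambda$ have least valuation. Write their quotients by $\lambda$ as $c_k + w_k'$ and $c_i + w_i'$, where the $c$'s lie in $\Qp$ and are not all zero, and $w'$ is a tuple from $M \cap \mu$. Substituting gives
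\[
G(w,z) = \lambda\, G_1(w,\rho,w',z')
\]
for a germ $G_1$ of $\Cc$ with $G_1(0,Z) = Q(1 + Z)$, where
\[
Q(X) = \sum_{i \le k-2} c_iX^i + c_kU(0)X^k.
\]
The polynomial $Q$ is non-zero, has degree at most $k$, and has no term in $X^{k-1}$. So it is not a multiple of $(X-1)^k$, and $G_1$ is regular of order less than $k$. We have used only identities of germs, field operations in $M(y)$, and values of germs on $M$. Hence the same equations hold for the images under $\sigma$.
\end{proof}

Let $\Pi \subseteq K \times K$ be the set of pairs
\[
\bigl(\lambda G(t),\ \sigma(\lambda)G(\sigma t)\bigr),
\]
where $\lambda \in H$, $t$ is admissible, and $G$ is a germ of $\Cc$. It is closed under multiplication. It is also closed under addition. Indeed, if $v(\lambda_1) \le v(\lambda_2)$, then by (\ref{valwt}) we have $\lambda_2/\lambda_1 = c + t_0$ with $c \in \Qp$ and $t_0 \in (H \cap \mu) \cup \{0\}$, and a non-zero $t_0$ can be added to an admissible tuple. By Claim~\ref{prep}, $\Pi$ is a field. It is therefore the graph of a field embedding $\tilde\sigma : L \to K$, where $L$ is a small subfield containing $M$ and $y$. This embedding agrees with $\sigma$ on $M$ and $y$.

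A non-zero element of $L \cap \mu$ has the form $\lambda U(t)$ with $\lambda \in H \cap \mu$. So it is the value of a germ at an admissible tuple. By (S1), $L$ is closed under the germs of $\Cc$, and $\tilde\sigma$ commutes with them. Finally, suppose $x \in K^\times$ and $x^N \in L$. Write $x^N = \lambda U(t)$ with $U(0) = 1$, and let $U_1$ be an $N$th root of $U$ in $\Cc$. Then $(x/U_1(t))^N = \lambda$, so $x/U_1(t) \in H$ and $x \in L$. We conclude by Lemma~\ref{closed}.
\end{proof}

\begin{theorem} \label{qe}
Let $\Cc$ be a quasianalytic system. Then $\QC$ has quantifier elimination and is $P$-minimal. Every substructure of a model is elementary, so every definable function is given by a term and there are definable Skolem functions.
\end{theorem}
\begin{proof}
An embedding of a small substructure is elementary for the ring language, so the element $y'$ in Proposition~\ref{extend} always exists. The isomorphisms between small substructures of $K$ thus form a back-and-forth system. This proves quantifier elimination.

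Now take $\sigma$ to be the identity in Proposition~\ref{extend}. We see that a $1$-type over a small substructure $M$ is determined by its restriction to the ring language. By compactness, every $M$-definable subset of $K$ is semialgebraic over $M$. This proves $P$-minimality. Such a set has a point in $M$ if it is non-empty, so $M \preceq K$ by the Tarski--Vaught test.

By compactness, definable functions and Skolem functions are given piecewise by terms. By quantifier elimination, the characteristic functions of the pieces are terms as well.
\end{proof}

\subsection{Expansions by smooth functions}
Let $\Rr = (\Qp,+,\cdot,\Ff)$ be as in the introduction, with constants for $\Qp$. We use Cluckers' theorem \cite{cluckers} that in a $P$-minimal field, the definable subsets of powers of the value group are the Presburger sets.

\begin{theorem} \label{criterion}
The following are equivalent:
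\begin{enumerate}
\item $\Rr$ is $P$-minimal.
\item Every definable function $\Nn \to \Nn$ on the value group is $O(n)$.
\item Every definable smooth germ with zero Taylor series is zero.
\end{enumerate}
\end{theorem}
\begin{proof}
\begin{description}
\item[$(1)\Rightarrow(2).$] Presburger functions are piecewise linear.
\item[$(2)\Rightarrow(3).$] Let $g$ be a definable smooth function whose germ is flat and non-zero. For large $n$, put $\nu(n) = \min\{\val g(x) : x \in (p^n\Zp)^m\}$, where $m$ is the number of variables. This is finite and definable, and $\nu(n)/n \to \infty$ by Fact~\ref{calc}(3).
\item[$(3)\Rightarrow(1).$] Let $\Cc$ be the system generated by $\Ff$. Its germs are definable in $\Rr$, so it is quasianalytic. Polydiscs are compact, so $\Cc$-functions are definable in $\Rr$. Conversely, the members of $\Ff$ are $\Cc$-functions. Thus $\Rr$ and $\QC$ have the same definable sets, and Theorem~\ref{qe} applies. \qedhere
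\end{description}
\end{proof}

\begin{theorem} \label{skolem}
If $\Rr$ is $P$-minimal, then it has definable Skolem functions. If moreover $\Ff$ is closed under partial derivatives, then $\Rr$ is model complete.
\end{theorem}
\begin{proof}
By the preceding proof, $\Rr$ has the same definable sets as $\QC$, where $\Cc$ is the quasianalytic system generated by $\Ff$. This gives Skolem functions.

Suppose $\Ff$ is closed under derivatives. Call a germ \emph{existential} if it has a smooth representative such that it and all its partial derivatives have graphs that are existentially definable in $\Rr$. The generators of $\Cc$ are existential. Sums, products, compositions and implicit functions of existential germs are existential, by the usual formulas for their derivatives. So is $\nabla_i g$ when $g$ is. Off the diagonal, its derivatives are given by the quotient rule. On the diagonal, they are rational multiples of derivatives of $g$, by Fact~\ref{calc}(3).

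Thus all germs of $\Cc$ are existential. By compactness of polydiscs and model completeness of the field $\Qp$, every function symbol of $\LC$ has an existentially definable graph. Hence every quantifier-free $\LC$-formula is equivalent to an existential formula of $\Rr$, and Theorem~\ref{qe} finishes the proof.
\end{proof}

\section{Generic smooth functions} \label{generic}

\subsection{Rapid functions}
For $f : \Zp \to \Qp$, the divided differences are defined by $f[x_0] = f(x_0)$ and
\[
f[x_0,\ldots,x_m] = \frac{f[x_0,\ldots,x_{m-1}] - f[x_1,\ldots,x_m]}{x_0 - x_m}.
\]
They are symmetric in the \emph{nodes} $x_i$, and $f$ is smooth if and only if they all extend continuously. The $m$th Taylor coefficient of $f$ at $x$ is $f_m(x) = f[x,\ldots,x]$, with $m+1$ nodes. The norms
\[
\|f\|_m = \max_{j \le m}\ \sup |f[x_0,\ldots,x_j]|
\]
make $C^\infty(\Zp)$ a Fr\'echet space \cite{schikhof}. We also apply divided differences to formal series in $S$. The divided difference of $S^n$ at $j$ nodes is the sum of all monomials of degree $n - j + 1$ in the nodes.

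\begin{definition} \label{rapid}
A function $f \in C^\infty(\Zp)$ is \emph{rapid} if for every ball $B \subseteq \Zp$ and every infinite arithmetic progression in $\Nn$, there are $n \ge 2$ in the progression and a power $M \ge p$ of $p$ such that:
\begin{enumerate}
\item $|f_n(x)| \ge M^{n^2}$ for all $x \in B$.
\item $|f_j(x)| \le M$ for all other pairs $(j,x)$ with $j \le n^2$ and $x \in \Zp$.
\end{enumerate}
\end{definition}

The Taylor series of a rapid function diverges at every point.

\begin{lemma} \label{bump}
Partition $\Zp$ into balls of radius $\delta$. Suppose that on each ball, $\varphi$ is either zero or $(x - x^*)^n$ for some $x^*$ in that ball. Then $\varphi$ is smooth and $|\varphi[x_0,\ldots,x_m]| \le \delta^{n-m}$ for all $m$.
\end{lemma}
\begin{proof}
Locally polynomial functions are smooth. The bound is clear if all the nodes lie in one ball. Otherwise, order them so that $|x_0 - x_m| > \delta$, and induct on $m$.
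\end{proof}

\begin{proposition} \label{baire}
The rapid functions are comeagre in $C^\infty(\Zp)$.
\end{proposition}
\begin{proof}
There are countably many balls and progressions. Fix one of each. The condition on $f$ is open, since it survives perturbations $g$ with $\|g\|_{n^2} \le 1$.

For density, take any $f$, any $m$, and $0 < \epsilon \le 1$. Choose $n > m + 1$ in the progression, a power $M \ge \max(p,\|f\|_{n^2})$ of $p$, and $\lambda \in \Qp$ with $|\lambda| = M^{n^2}$. Take $\varphi$ as in Lemma~\ref{bump}, with support exactly $B$, and with $\delta$ so small that $|\lambda|\delta \le \epsilon$. Then $\|\lambda\varphi\|_{n-1} \le \epsilon$, the coefficient $\varphi_n$ is the characteristic function of $B$, and $\varphi_j = 0$ for $j > n$. So $f + \lambda\varphi$ satisfies the condition.
\end{proof}

The progressions are there because of the following lemma. An \emph{exponential polynomial} is a finite sum $\sum_\gamma Q_\gamma(n)\gamma^n$, with distinct $\gamma \in \Qp^\times$ and polynomials $Q_\gamma$ over $\Qp$.

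\begin{lemma} \label{exppoly}
If $e(n)$ is a non-zero exponential polynomial, there are $C$ and an infinite arithmetic progression on which $|e(n)| \ge C^{-n}$.
\end{lemma}
\begin{proof}
Let $a$ be the least valuation of a $\gamma$ with $Q_\gamma \ne 0$. Then $e(n) = p^{an}(e^*(n) + o(1))$, where $e^*$ is a non-zero exponential polynomial whose bases are units. The function $e^*$ is not identically zero on $\Nn$, and it is continuous for the profinite topology. So $|e^*|$ is a non-zero constant on some residue class.
\end{proof}

\subsection{Presentations}
Fix $f \in C^\infty(\Zp)$. Let $\Cc(f)$ be the system generated by $f$ and the restricted analytic functions. We first put its germs in a standard form.

A \emph{presentation} consists of distinct points $a_1,\ldots,a_k \in \Zp$, an integer $s \ge 1$, and an equation
\begin{equation} \label{pres}
Y = U\bigl(X,\Delta_1(Y;G),\ldots,\Delta_q(Y;G)\bigr).
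\end{equation}
Here $X$ and $Y$ are tuples of variables, $U$ is an analytic germ with $U(0) = 0$, and $G = (G_1,\ldots,G_k)$ stands for a tuple of functions or formal series in one variable $S$. Each $\Delta_j$ is a divided difference of one $G_i$ with at most $s$ nodes. Each node is one of the variables in $Y$ or the constant $0$.

We let $G$ range over
\[
\Vv = \bigl(S^{s+1}\Qp[[S]]\bigr)^k,
\]
and write $S^ne_i$ for the element of $\Vv$ with $S^n$ in place $i$ and zero elsewhere. For $G \in \Vv$, each $\Delta_j$ has order at least $2$ in $Y$. So (\ref{pres}) has a unique formal solution $Y(X;G)$ without constant term, obtained by iteration. We can also take $G$ to be the tuple $F$ of smooth functions
\[
F_i(S) = f(a_i + S) - \sum_{j \le s} f_j(a_i)S^j.
\]
Then (\ref{pres}) has a unique smooth solution $Y(X)$ with $Y(0) = 0$. Its Taylor series is $Y(X;\hat{F})$.

\begin{lemma} \label{normalform}
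If $g$ is a germ of $\Cc(f)$, then $g - g(0)$ is a component of the smooth solution of some presentation.
\end{lemma}
\begin{proof}
Let $\Dd$ be the closure under (S1) and (S2) of the analytic germs and the germs $f[a + T_0,\ldots,a + T_m]$, for $a \in \Zp$ and $m \ge 0$. We check by induction that $\Dd$ satisfies (S3). The difference quotients of the generators are generators. For a composition, changing one argument at a time gives
\[
\nabla_i(g \circ \Phi) = \sum_j (\nabla_j g)(\Psi_j)\,\nabla_i\Phi_j,
\]
where $\Psi_j$ is a tuple of components of $\Phi$, evaluated at one of the two arguments. For an implicit function $h$, this formula applied to $g(T,h(T)) = 0$ gives a linear equation for $\nabla_i h$ whose leading coefficient is a unit. So $\Cc(f) \subseteq \Dd$.

Next, for each $g \in \Dd$, the germ $g - g(0)$ is a component of the solution of a square system
\[
E(X,Y,\Delta(Y)) = 0
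\]
with invertible Jacobian in $Y$ at the origin. Here $E$ is analytic, and $\Delta(Y)$ is a tuple of divided differences $f[a + Y_{j_0},\ldots,a + Y_{j_m}]$. This is clear for the generators. For a composition, put the systems together; the Jacobian is block triangular. For the implicit function defined by $g(X,Z) = 0$, make $Z$ an unknown and add the equation saying that the component $g$ vanishes. The Jacobian stays invertible because $\partial g/\partial Z(0) \ne 0$.

Let $a_1,\ldots,a_k$ be the points $a$ that occur, and let $s$ bound the numbers of nodes. Each entry of $\Delta(Y)$ is a polynomial in $Y$ plus a divided difference $Z_j$ of some $F_i$. The $Z_j$ have order at least $2$, so they do not contribute to the Jacobian. Treating them as variables, the analytic implicit function theorem solves the system in the form $Y = U(X,Z)$.
\end{proof}

\begin{lemma} \label{estimates}
For each presentation there is a power $C$ of $p$ with the following properties. Let $G \in \Vv$, and let $M \ge 1$ be a power of $p$.
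\begin{enumerate}
\item For $n > s$, the coefficient of $\lambda^j$ in $Y(X;G + \lambda S^ne_i)$ has order greater than $j(n-s)$ in $X$. The coefficients of degree $N$ in $Y(X;G)$ are polynomials in the coefficients of $G$ of degree less than $N + s$.
\item If those coefficients of $G$ have absolute value at most $M$, then the coefficients of degree $N$ in $Y(X;G)$ have absolute value at most $(CM)^{2N}$.
\item Suppose $G$ is a tuple of polynomials with all coefficients of absolute value at most $M$. Let $\epsilon = 1/(CM)$. For $|x| \le \epsilon^2$, the series $Y(x;G)$ converges, and it is the only solution of (\ref{pres}) at $X = x$ with $|Y| \le \epsilon$.
\end{enumerate}
Parts (1) and (2) remain true if the coefficients of $G$ lie in a polynomial ring over $\Qp$ with the Gauss norm.
\end{lemma}
\begin{proof}
For (1), give each variable in $X$ degree $1$, and give $\lambda$ degree $-(n-s)$. The contribution of $\lambda S^n$ to a $\Delta_j$ is $\lambda$ times a form of degree at least $n - s + 1$ in $Y$. So at each stage of the iteration, all terms of $Y$ have degree at least $1$. This proves the first assertion, and the second follows.

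For (2) and (3), we may assume by (1) that $G$ is as in (3). Take a power $C_0 \ge 1$ of $p$ such that the coefficients of degree $N$ in $U$ have absolute value at most $C_0^N$, and put $C = pC_0$. Take $\eta \in \Qp$ with $|\eta| = \epsilon$, and substitute $X = \eta^2X'$ and $Y = \eta Y'$. All the arguments of $U$ now have coefficients of absolute value at most $M\epsilon^2$. So (\ref{pres}) becomes $Y' = U'(X',Y')$, where $U'$ is a restricted power series with coefficients of absolute value at most $C_0M\epsilon = 1/p$. This is a contraction on the unit polydisc, and its solution is a restricted power series over $\Zp$. Both statements follow.
\end{proof}

\subsection{Formal identities}
Call a presentation \emph{reduced} if every variable $Y_j$ that occurs as a node has $Y_j(X;\hat{F}) \ne 0$. For $P \in \Vv$, let $\partial_P$ denote the derivative with respect to $G$ in the direction $P$. It makes sense coefficient by coefficient, by Lemma~\ref{estimates}(1).

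A \emph{list} is a finite sequence of nodes of the presentation, with repetitions allowed, in which the constant $0$ occurs at most $s$ times. Lists are evaluated at the formal solution.

\begin{lemma} \label{variation}
For each $d \ge 1$, each component of $\partial_{P^1} \cdots \partial_{P^d} Y(X;\hat{F})$ is a finite sum of terms
\[
B \cdot P^1_{i_1}[\nu_1] \cdots P^d_{i_d}[\nu_d],
\]
where the series $B \in \Qp[[X]]$, the indices $i_h$ and the lists $\nu_h$ do not depend on $P^1,\ldots,P^d \in \Vv$.
\end{lemma}
\begin{proof}
Differentiating (\ref{pres}) gives
\[
\partial_P Y = (I - J)^{-1}\,\frac{\partial U}{\partial Z}\,\Delta(Y;P), \qquad J = \frac{\partial U}{\partial Z}\,\frac{\partial \Delta}{\partial Y},
\]
where $Z$ denotes the last $q$ arguments of $U$. The matrix $J$ has no constant term. The derivative of a divided difference with respect to a node is the divided difference with that node repeated. So for a list $\nu$,
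\[
\partial_P\bigl(G_i[\nu]\bigr) = P_i[\nu] + \sum_u G_i[\nu,u]\,\partial_P u,
\]
where $u$ runs over the entries of $\nu$ other than the constant $0$. The same formula holds for $\partial_P(P'_i[\nu])$, without the first term. No new occurrences of $0$ are created.

Let $\mathfrak{A}$ be the ring of functions of $G$ generated by the analytic germs in $(X,\Delta(Y;G))$, the $G_i[\nu]$, and $\det(I-J)^{-1}$. By these formulas, $\partial_P$ sends each element of $\mathfrak{A}$, and each $P'_i[\nu]$, to a sum of terms of the required shape with coefficients in $\mathfrak{A}$. The lemma follows by induction on $d$.
\end{proof}

\begin{proposition} \label{formal}
Suppose that $f$ is rapid and the presentation is reduced. If a component $Y_1$ satisfies $Y_1(X;\hat{F}) = 0$, then $Y_1(X;G) = 0$ for all $G \in \Vv$.
\end{proposition}
\begin{proof}
Suppose not. The coefficients of $Y_1(X;G)$ are polynomials in $G$, so
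\[
\partial_{P^1} \cdots \partial_{P^d} Y_1(X;\hat{F}) \ne 0
\]
for some $P^1,\ldots,P^d$ of the form $S^ne_i$. Take $d$ minimal, so that $d \ge 1$. Choose a tuple $b$ from $\Zp$ such that this series, and all the non-zero nodes, remain non-zero under the substitution $X = b\tau$. Put
\[
c(G) = \partial_{P^1} \cdots \partial_{P^{d-1}} Y_1(b\tau;G) \in \Qp[[\tau]].
\]
Then $c(\hat{F}) = 0$. Let $i$ be the index with $P^d = S^{n_0}e_i$. For $n > s$, expand
\[
c(\hat{F} + \lambda S^ne_i) = \sum_{j \ge 1} \lambda^j c_j(n), \qquad c_j(n) \in \Qp[[\tau]].
\]
By construction $c_1(n_0) \ne 0$.

The series $c(G)$ is the coefficient of $\lambda_1 \cdots \lambda_{d-1}$ in $Y_1(b\tau;G + \sum_h \lambda_hP^h)$. So the bounds in Lemma~\ref{estimates}(1) and (2) apply to it. In particular, $c_j(n)$ has order greater than $j(n-s)$.

\begin{claim} \label{leading}
There are integers $E \ge 1$ and $l$, and exponential polynomials $\xi_1,\ldots,\xi_E$, not all zero, such that for all large $n$ the coefficient of $\tau^{En+l}$ in $c(\hat{F} + \lambda S^ne_i)$ is $\sum_{j \le E} \lambda^j \xi_j(n)$.
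\end{claim}
\begin{proof}[Proof of the claim]
Let $\nu$ be a list with $m \le s$ zeros, and let $n > s$. If $\nu$ has no other entries, then $S^n[\nu] = 0$. Otherwise $S^n[\nu]$ is the divided difference of $S^{n-m}$ at the remaining nodes, which are non-zero elements of $\tau\Qp[[\tau]]$. Over the field $\Qp((\tau))$, a divided difference is a fixed linear combination of derivatives at its distinct nodes. So $S^n[\nu] = \sum_u u^n R_u(n)$, where $u$ runs over the non-zero nodes and $R_u$ is a polynomial over $\Qp((\tau))$.

By Lemma~\ref{variation}, each $c_j(n)$ is therefore a finite sum $\sum_w w^n R_w(n)$, where $w$ is a product of $j$ non-zero nodes. Write $w = \gamma\tau^E(1 + O(\tau))$, where $E \ge j$. The coefficients of $(1 + O(\tau))^n$ are polynomials in $n$. Hence for all $n > s$,
\[
c_j(n) = \sum_{E \ge j}\ \sum_l \xi_{j,E,l}(n)\,\tau^{En + l},
\]
where the $\xi_{j,E,l}$ are exponential polynomials. For fixed $j$, only finitely many $E$ occur and $l$ is bounded below.

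As $c_1(n_0) \ne 0$, some $\xi_{j,E,l}$ is non-zero. Take the lexicographically least pair $(E,l)$ for which this happens for some $j$. It exists because $j \le E$. Let $n$ be large. For $j \le E$, the terms with a larger value of $E$ have order greater than $En + l$. For $j > E$, the whole series $c_j(n)$ has order greater than $(E+1)(n-s) \ge En + l$. So we can take $\xi_j = \xi_{j,E,l}$.
\end{proof}

Let $j_0$ be maximal with $\xi_{j_0} \ne 0$. By Lemma~\ref{exppoly}, there are a constant $C_1$ and a progression on which $|\xi_{j_0}(n)| \ge C_1^{-n}$ and $|\xi_j(n)| \le C_1^n$ for all $j$. Let $B$ be a ball containing $a_i$ and no other point of the presentation. Apply Definition~\ref{rapid} to $B$ and to tails of this progression. We get arbitrarily large $n$, each with its constant $M \ge p$.

Put $\lambda = -f_n(a_i)$ and $N = En + l$, and let $\alpha$ be the coefficient of $\tau^N$ in $c(\hat{F} + \lambda S^ne_i)$. Since $|\lambda| \ge M^{n^2}$, the term with $j = j_0$ dominates in Claim~\ref{leading} when $n$ is large. So
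\[
|\alpha| \ge M^{n^2}C_1^{-n}.
\]
On the other hand, adding $\lambda S^ne_i$ cancels the one large coefficient of $\hat{F}$. All coefficients of $\hat{F} + \lambda S^ne_i$ of degree at most $n^2$ now have absolute value at most $M$, and $N + s \le n^2$. By Lemma~\ref{estimates}(2),
\[
|\alpha| \le (CM)^{2N}.
\]
As $N = O(n)$ and $M \ge p$, these bounds are incompatible for large $n$.
\end{proof}

\subsection{Quasianalyticity}
\begin{proposition} \label{qa}
If $f$ is rapid, then $\Cc(f)$ is quasianalytic.
\end{proposition}
\begin{proof}
By Lemma~\ref{normalform}, it suffices to show that every flat component of the smooth solution $Y(X)$ of a presentation is zero.

First suppose that the presentation is reduced, and let $Y_1$ be a flat component. For $x$ near $0$, let $z_0,\ldots,z_r$ consist of $s+1$ zeros, followed by the nodes of all the $\Delta_j$ evaluated at $Y(x)$, with repetitions. The length $r$ does not depend on $x$, and the $z_j$ lie in $\Zp$. Form the Newton interpolation polynomials
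\[
G_i(S) = \sum_{j=0}^r F_i[z_0,\ldots,z_j]\,(S - z_0)\cdots(S - z_{j-1}).
\]
The first $s+1$ terms vanish, so $G \in \Vv$. The coefficients of $G$ are bounded by a power $M \ge \max_i \|F_i\|_r$ of $p$, independent of $x$. Moreover, $G_i$ and $F_i$ have the same divided difference on each subsequence of $z_0,\ldots,z_r$. This is clear for distinct nodes, and holds in general by continuity. Thus $Y(x)$ solves (\ref{pres}) for $G$ at $X = x$. When $x$ is small enough, Lemma~\ref{estimates}(3) gives $Y(x) = Y(x;G)$, and Proposition~\ref{formal} gives $Y_1(x) = 0$.

Now take any presentation, and let $I$ be the set of indices of its flat components. Wherever a variable $Y_j$ with $j \in I$ occurs as a node, replace it by the constant $0$. The new presentation has the same formal solution at $\hat{F}$, so it is reduced. By the first case, its smooth solution $Y^\circ$ has $Y_j^\circ = 0$ for $j \in I$. But then $Y^\circ$ also solves the original equation. By uniqueness, $Y = Y^\circ$.
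\end{proof}

\begin{theorem} \label{main}
If $f$ is rapid, then $(\Qan,f)$ is $P$-minimal and has definable Skolem functions, and the Taylor series of $f$ diverges at every point. The rapid functions are comeagre in $C^\infty(\Zp)$.
\end{theorem}
\begin{proof}
The structure $(\Qan,f)$ has the same definable sets as $\mathbb{Q}_{p,\Cc(f)}$. Apply Proposition~\ref{qa}, Theorem~\ref{qe} and Proposition~\ref{baire}.
\end{proof}

\begin{corollary} \label{amalg}
\begin{enumerate}
\item Every $h \in C^\infty(\Zp)$ is a difference of two rapid functions.
\item Every closed set $Z \subseteq \Zp$ has the form $\{x : f(x) = g(x)\}$ with $f$ and $g$ rapid.
\item There are $f$ and $g$ such that $(\Qan,f)$ and $(\Qan,g)$ are $P$-minimal, while $(\Qp,+,\cdot,f,g)$ interprets $(\Zz,+,\cdot)$. In particular, $\Qp$ has no largest $P$-minimal expansion.
\end{enumerate}
\end{corollary}
\begin{proof}
\begin{enumerate}
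\item The set of rapid functions and its translate by $h$ are comeagre, so they meet.
\item By (1), it suffices to find a smooth function with zero set $Z$. We may assume $Z \ne \varnothing$. Let $\chi_d$ be the characteristic function of the set of points at distance exactly $p^{-d}$ from $Z$. By Lemma~\ref{bump} with $n = 0$, we have $\|\chi_d\|_m \le p^{(d+1)m}$. So $\sum_{d \ge 0} p^{d^2}\chi_d$ converges in $C^\infty(\Zp)$, and its zero set is $Z$.
\item Apply (2) to $Z = \{0\} \cup \{p^{n^2} : n \in \Nn\}$. The set of squares is then definable in the value group $(\Zz,+,<)$. Taking differences of consecutive squares defines the squaring function, and hence multiplication. This cannot happen in a $P$-minimal structure, by \cite{cluckers}. \qedhere
\end{enumerate}
\end{proof}

\section{Open problems}

Theorem~\ref{criterion} describes the $P$-minimal structures generated by smooth functions on polydiscs. By Theorem~\ref{skolem}, the example of \cite{CN} is not of this kind. We do not know whether every $P$-minimal expansion of $\Qp$ with definable Skolem functions is of this kind. In the real case there are o-minimal structures without smooth cell decomposition \cite{LGR}, which suggests a negative answer.

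Our examples are built from generic functions. It would be interesting to have a natural quasianalytic system larger than the analytic one, playing the role of the Denjoy--Carleman classes.

Finally, our proof of model completeness uses constants for all elements of $\Qp$, because we expand functions around arbitrary standard points. Can the constants be removed, for example for the restricted exponential?

\end{document}
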